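\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[A Carleson-Hunt endpoint theorem]{A Carleson-Hunt endpoint theorem in superreflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Hunt's endpoint inequality is proved for maximal polynomial modulations of operator-valued Calder\'on-Zygmund operators. The domain space is any superreflexive Banach space and the range space is arbitrary. It follows that the Fourier series of a function in $L\log L\log\log\log L$ with values in a UMD space converges almost everywhere, which answers Rubio de Francia's question in Antonov's class. It also follows that the polynomial Carleson operator is of weak type on that class, and that its weak-$L^p$ norm is $O(1/(p-1))$ as $p\to1$.
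\end{abstract}
\maketitle

\section{Introduction}
Hunt \cite{Hu} extended Carleson's convergence theorem \cite{Ca} to $L^p$, $p>1$, by way of a distributional inequality. That inequality holds more information than the $L^p$ bounds do. Sj\"olin \cite{Sj1} and then Antonov \cite{An} used it to reach Orlicz classes very close to $L^1$. Set
\[
\Phi(u)=u\log(e+u)\log\log\log\big(e^{e^e}+u\big).
\]

\begin{theorem}[Carleson-Hunt-Antonov Theorem]\label{classical}
Let $S_N$ be the partial sum operators for Fourier series on $\mathbb T$. There is a constant $C$ such that, for measurable $E\subset\mathbb T$ and $t>0$,
\[
\Big|\Big\{\sup_N|S_N\chi_E|>t\Big\}\Big|\le C\,\frac{|E|}t\log\Big(e+\frac1t\Big)e^{-t/C}.
\]
If $\int_{\mathbb T}\Phi(|f|)<\infty$, then $S_Nf\to f$ almost everywhere.
\end{theorem}

We aim to carry Theorem \ref{classical} to two settings in which the $L^p$ theory is known but the endpoint theory has been missing.

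The first is that of vector-valued functions. Rubio de Francia \cite{RdF} proved Carleson's theorem in UMD lattices and asked about other UMD spaces. Hyt\"onen and Lacey \cite{HL} treated complex interpolation spaces between a UMD space and a Hilbert space. For $1<p<\infty$ the question has just been settled, in \cite{CJOW} for Walsh series and in \cite{UMD} for Fourier series. Nearer to $L^1$, the best result we know for a general UMD space is that of Parcet, Soria and Xu \cite{PSX}: if $f\in L(\log L)^{1+\delta}$, then $\|S_Nf\|=o(\log\log N)$ almost everywhere. Corollary \ref{Fourier} replaces this growth bound by convergence, in a larger class.

The second is that of polynomial phases. Answering a question of Stein, Lie \cite{Lie} and Zorin-Kranich \cite{ZK} proved that maximal polynomial modulations of singular integrals are bounded on $L^p$ for $1<p<\infty$. Their work extends that of Sj\"olin \cite{Sj2} and of Stein and Wainger \cite{SW}. As far as we know, neither Hunt's inequality nor Antonov's class has been obtained for these operators in degree two or more, even for scalar functions.

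One result, Theorem \ref{main}, covers both settings. It allows operator-valued kernels and asks only that the domain space be superreflexive. The UMD property enters the application to Fourier series solely through the boundedness of the unmodulated Hilbert transform. For scalar Fourier series, convergence in $L\log L$ has recently been announced in \cite{OA}. We do not reach that class here.

Our use of an estimate with constant one takes a cue from Masty{\l}o and Sinnamon's lattice version \cite{MS} of the Christ-Kiselev theorem \cite{CK}. They renorm the spaces so that the lower and upper estimates hold with constant one. An induction over any number of pieces then has bounded cost, provided that the lower exponent of the domain is smaller than the upper exponent of the range. Our lower estimate is analogous, with separated phases in place of disjoint supports. The next section produces a lower $q$-estimate with constant one. In Section \ref{sec:main} an induction over scales turns it into a covering theorem, and the pieces are summed in a space $L^s$ whose exponent exceeds that of the covering. The last two sections contain the consequences.

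The plan of selecting large local coefficients, and then using an exponential estimate for each selected phase, goes back to \cite{Ca} and \cite{Hu}. The closest relative of our covering theorem is the single tile packing property of UMD spaces, \cite[Theorem B]{UMD}, which concerns linear phases. No form of Carleson's theorem is assumed below.

\subsection{Preliminaries}

On $\mathbb R^n$, $|x|$ is the maximum norm and $B(x,\rho)=\{y:|y-x|\le\rho\}$. Cubes have sides parallel to the axes. A cube $I$ has side length $\ell(I)$ and concentric dilates $aI$. We write $\langle g\rangle_I$ for the mean of $g$ over $I$, and $Mg(x)=\sup_\rho\langle\|g\|\rangle_{B(x,\rho)}$. If a cube is divided into congruent cubes $J$, then $\avg_J$ is the arithmetic mean over them. We set $e(t)=e^{2\pi it}$.

Fix $d\ge1$. A \emph{phase} is a real polynomial on $\mathbb R^n$ of degree at most $d$ without constant term. The phases form a vector space $\mathcal Q$ of finite dimension $D$, and each cube $I$ gives it a norm,
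\[
[P]_I=\sup_{x,y\in I}|P(x)-P(y)|.
\]
A set of phases is \emph{$L$-separated on $I$} if $[P-P']_I\ge L$ for any two distinct members. We use four facts, in which $C_0\ge1$ depends only on $n$ and $d$.
\begin{itemize}
\item[(P1)] If $J\subset I$ and $\ell(J)=h\ell(I)$, then $C_0^{-1}h^d[P]_I\le[P]_J\le C_0h[P]_I$.
\item[(P2)] $|\langle e(P)\rangle_I|\le C_0[P]_I^{-1/d}$.
\item[(P3)] If $P\ne0$ and $I$ is divided into cubes $J$ of side $h\ell(I)$, then the proportion of them with $[P]_J\le\theta h[P]_I$ is at most $C_0\theta^{1/d}$.
\item[(P4)] For $\rho\ge1$, an $L$-separated subset of a ball of radius $\rho L$ in $\mathcal Q$ has at most $(3\rho)^D$ elements.
\end{itemize}
Equivalence of norms gives (P1), and comparison of volumes gives (P4). Fact (P2) is van der Corput's estimate. Fact (P3) follows from the sublevel set estimate for polynomials, since $|\nabla P|\le C\theta\sup_I|\nabla P|$ on the cubes in question. Both estimates are in \cite[Section 2]{SW}.

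Throughout, $X$ is a superreflexive complex Banach space. Every UMD space is one; see \cite{HNVW} for background. By Pisier's theorem \cite{Pi}, there are an equivalent norm on $X$, an exponent $r_0\in[2,\infty)$ and a $c>0$ such that
\begin{equation}\label{convex}
\Big\|\frac{x+y}2\Big\|^{r}+c\|x-y\|^{r}\le\frac{\|x\|^{r}+\|y\|^{r}}2
\end{equation}
for $r=r_0$. Averaging $\|e(t)x\|^{r_0}$ over $t$ makes the norm complex homogeneous. We use this norm from now on. Raising \eqref{convex} to a power shows that it holds for every $r\ge r_0$, with another $c$. Taking $x=g(z)$ and $y=\langle g\rangle_I$, averaging in $z$ and using Jensen's inequality, we get
\begin{equation}\label{variance}
\big\langle\|g-\langle g\rangle_I\|^r\big\rangle_I\le C_r\big(\langle\|g\|^r\rangle_I-\|\langle g\rangle_I\|^r\big),\qquad r\ge r_0.
\end{equation}

The \emph{local coefficients} of an $X$-valued function $g$ are
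\[
g_I(P)=\langle e(-P)g\rangle_I.
\]
The space $X$ has nontrivial type, so by Bourgain's theorem (\cite{Bo}, or \cite[Section 13.1]{HNVW}) the Fourier transform is bounded from $L^{r_0'}(\mathbb R^n;X)$ to $L^{r_0}(\mathbb R^n;X)$, once $r_0$ is large enough. We use this in the form
\begin{equation}\label{HY}
\sum_{P\in\Xi}\|g_I(P)\|^{r_0}\le A\,\langle\|g\|^{r_0}\rangle_I
\end{equation}
for sets $\Xi$ of \emph{linear} phases that are $1$-separated on $I$. To derive it, let $I$ be the unit cube and let $g$ vanish off $I$. Take a Schwartz function $\varphi$ equal to $1$ on $I$. Then $\|\hat g\|^{r_0}\le C\|\hat g\|^{r_0}*|\hat\varphi|$ pointwise, and we sum over the frequencies.

Let $Y$ be any complex Banach space and fix $0<\alpha\le1$. A \emph{Calder\'on-Zygmund operator} is an operator $T:L^2(\mathbb R^n;X)\to L^2(\mathbb R^n;Y)$ of norm at most $1$, given off the support of its argument by an $\mathcal L(X,Y)$-valued kernel that satisfies $\|K(x,y)\|\le|x-y|^{-n}$ and
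\[
\|K(x,y)-K(x,y')\|+\|K(y,x)-K(y',x)\|\le\frac{|y-y'|^\alpha}{|x-y|^{n+\alpha}}
\]
for $2|y-y'|\le|x-y|$. Its maximal truncation is
\[
T_\sharp g(x)=\sup_{0<a<b<\infty}\Big\|\int_{a<|x-y|\le b}K(x,y)g(y)\,dy\Big\|.
\]
The $L^s$ theory of $T$ and Cotlar's inequality hold in arbitrary Banach spaces (see \cite{RRT} and \cite[Chapter 11]{HNVW}), and they give
\begin{equation}\label{CZ}
\|T_\sharp g\|_s\le Cs\|g\|_s,\qquad 2\le s<\infty.
\end{equation}
Unless we indicate otherwise, constants depend only on $X$, $n$, $d$ and $\alpha$.

\section{Lower $q$-estimates for separated phases}

A finite set $\Xi$ of phases is \emph{$\gamma$-thin on $I$} if
\[
\#\{P\in\Xi:\|g_I(P)\|>\lambda\}\le(2/\lambda)^\gamma
\]
for all $g:I\to X$ with $\|g\|_\infty\le1$ and all $0<\lambda\le1$. Subsets and translates of a $\gamma$-thin set are $\gamma$-thin.

The first lemma plays the role of \cite[Lemma 2.2]{MS}. A thin set satisfies a lower estimate with some constant, and \eqref{variance} lets us trade that constant for a larger exponent.

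\begin{lemma}\label{one}
For each $\gamma>0$ there are $q\ge2$ and $C_\gamma\ge1$ with the following properties. Let $L\ge1$, let $\Xi$ be nonempty, $\gamma$-thin and $L$-separated on $I$, and let $\|f\|_\infty\le1$.
\begin{itemize}
\item[{\rm(i)}] We have $\sum_{P\in\Xi}\|f_I(P)\|^q\le\langle\|f\|^q\rangle_I+C_\gamma/L$.
\item[{\rm(ii)}] Let $I$ be divided into congruent cubes $J$ and let $R\in\Xi$. If $[P-R]_J\le1/L$ for all $P\in\Xi$ and all $J$, then
\[
\sum_{P\in\Xi}\|f_I(P)\|^q\le\avg_J\|f_J(R)\|^q+C_\gamma(\#\Xi-1)/L.
\]
\end{itemize}
\end{lemma}
\begin{proof}
In this proof constants may depend on $\gamma$. Fix $r>\max\{r_0,2\gamma,dD\}$. Suppose $\langle\|g\|^2\rangle_I=1$ and $0<\lambda\le1$. Removing the part of $g$ where $\|g\|>2/\lambda$ changes each coefficient by at most $\lambda/2$. Thinness, applied to $\lambda/2$ times the remaining part, shows that at most $(8/\lambda^2)^\gamma$ phases in $\Xi$ have $\|g_I(P)\|>\lambda$. No coefficient exceeds $1$. Integration in $\lambda$ and homogeneity now give, for all $g$,
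\begin{equation}\label{lower}
\sum_{P\in\Xi}\|g_I(P)\|^r\le C\langle\|g\|^2\rangle_I^{r/2}\le C\langle\|g\|^r\rangle_I.
\end{equation}

For (i), modulate $f$ and translate $\Xi$ so that $0\in\Xi$ and $a=f_I(0)$ has the largest norm among the coefficients. By (P2) and (P4),
\[
\sum_{P\in\Xi\setminus\{0\}}|\langle e(-P)\rangle_I|^r\le C\sum_{i\ge0}2^{iD}(2^iL)^{-r/d}\le C/L.
\]
Put $F=\langle\|f\|^r\rangle_I$. Since $f_I(P)=(f-a)_I(P)+\langle e(-P)\rangle_I\,a$, the last estimate, \eqref{lower} and \eqref{variance} provide a $C_1\ge1$ such that
\[
\sum_{P\in\Xi\setminus\{0\}}\|f_I(P)\|^r\le C_1(F-\|a\|^r)+C/L.
\]
Take $q=C_1r$. The maximality of $\|a\|\le1$ and the convexity of $t\mapsto t^{q/r}$ give
\[
\sum_{P\in\Xi}\|f_I(P)\|^q\le\|a\|^q+\frac qr\|a\|^{q-r}(F-\|a\|^r)+\frac CL\le F^{q/r}+\frac CL.
\]
Since $F^{q/r}\le\langle\|f\|^q\rangle_I$, this proves (i).

If $\#\Xi=1$, then (ii) is Jensen's inequality. Otherwise let $g=e(R)f_J(R)$ on each $J$. Then $\|g\|_\infty\le1$ and $\langle\|g\|^q\rangle_I=\avg_J\|f_J(R)\|^q$. On each $J$ the function $e(-R)(f-g)$ has mean zero and $e(R-P)$ varies by at most $2\pi/L$. Hence $\|f_I(P)-g_I(P)\|\le4\pi/L$ for $P\in\Xi$. Apply (i) to $g$, use $\#\Xi\le2(\#\Xi-1)$, and enlarge $C_\gamma$.
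\end{proof}

We must now show that separated sets are thin. When $d=1$ this is immediate from \eqref{HY}. For higher degrees we start with sets in which all distances have comparable logarithms.

\begin{lemma}\label{level}
There is a $\gamma_0$ such that, if $\rho\ge1$ and $\rho^{2/3}\le[P-P']_I\le\rho$ for all distinct $P,P'\in\Xi$, then $\Xi$ is $\gamma_0$-thin on $I$.
\end{lemma}
\begin{proof}
Fix $g$ and $\lambda$ as in the definition. We may assume that $I$ is the unit cube, that $\|g_I(P)\|>\lambda$ for all $P\in\Xi$, and that $0\in\Xi$. Let $N=\lceil(A+1)(2/\lambda)^{r_0}\rceil$. If $\#\Xi<N$ we are done, so fix a subset $\Xi_0$ with $N$ elements.

The second derivatives of each $P\in\Xi$ are at most $C\rho$ on $I$. So we can divide $I$ into cubes $J$ of side $h\ge c(\lambda/\rho)^{1/2}$ in such a way that $[P-P_J]_J\le\lambda/(4\pi)$, where $P_J$ is the linear phase having the same gradient as $P$ at the center of $J$. Then $\|g_J(P_J)\|\ge\|g_J(P)\|-\lambda/2$, and therefore
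\[
\avg_J\|g_J(P_J)\|^{r_0}\ge(\lambda/2)^{r_0}.
\]
If $[P-P']_J>2$ for all distinct $P,P'\in\Xi_0$, then the corresponding $P_J$ are $1$-separated on $J$ and \eqref{HY} applies to them. By (P3) with $\theta=2/(h\rho^{2/3})$, this condition fails for a proportion at most $CN^2(\lambda^{-1/2}\rho^{-1/6})^{1/d}$ of the cubes. Summing over $\Xi_0$ gives
\[
A+1\le N(\lambda/2)^{r_0}\le A+CN^3(\lambda^{-1/2}\rho^{-1/6})^{1/d}.
\]
Thus $\rho\le(2/\lambda)^C$, and (P4) gives $\#\Xi\le(3\rho)^D\le(2/\lambda)^{\gamma_0}$.
\end{proof}

A general separated set may have many levels of clustering. The constant one in Lemma \ref{one} lets us pass through all of them. The pruning step in the next proof is taken from metric Ramsey theory; see \cite[Section 3]{BLMN}.

\begin{proposition}\label{thin}
There is a $\gamma$ such that every finite set that is $1$-separated on a cube $Q$ is $\gamma$-thin on $Q$.
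\end{proposition}
\begin{proof}
We may assume that $Q$ is the unit cube. Let $q_0$ and $C_{\gamma_0}$ be given by Lemma \ref{one} for $\gamma_0$, and fix an integer $\tau$ with $4d(9/10)^\tau\le1/20$. Given $\|f\|_\infty\le1$ and $0<\lambda\le1$, put
\[
N=\lceil2\lambda^{-q_0}\rceil^\tau,\qquad L=(2C_0C_{\gamma_0}N)^{20}.
\]
It suffices to show that at most $N(3L)^D$ of the phases have $\|f_Q(P)\|>\lambda$. If there were more, then by (P4) they would include an $L$-separated set $\Xi$ with $N$ elements. We show that this is impossible.

For $i\in\mathbb Z$ let $\rho_i=L^{(10/9)^i}$. Join $P,P'\in\Xi$ when $[P-P']_Q<\rho_i$, and call the connected components \emph{$i$-clusters}. They have diameter at most $N\rho_i$ and mutual distances at least $\rho_i$. They are singletons for $i\le0$, and there is only one for large $i$.

For $1\le a\le\tau$, call a subset of $\Xi$ \emph{$a$-pruned} if it meets two $(i-1)$-clusters inside one $i$-cluster only when $i\equiv a\pmod\tau$. Let $N_a(\Gamma)$ be the largest size of an $a$-pruned subset of $\Gamma$. Suppose the $i$-cluster $\Gamma$ is the union of the $(i-1)$-clusters $\Gamma_u$. Then $N_a(\Gamma)$ equals $\sum_uN_a(\Gamma_u)$ if $a\equiv i$, and equals $\max_uN_a(\Gamma_u)$ otherwise. By induction on $i$,
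\[
\prod_aN_a(\Gamma)\ge\sum_u\prod_aN_a(\Gamma_u)\ge\#\Gamma.
\]
So for some $a$ there is an $a$-pruned set $\Xi'$ with $\#\Xi'\ge N^{1/\tau}\ge2\lambda^{-q_0}$. Call its nonempty intersections with the $i$-clusters \emph{$i$-traces}.

Let $h_i=1$ for $i\le0$. For $i\ge1$ let $h_i$ be the largest power of $2$ not exceeding $\rho_i^{-3}$. In both cases $h_i\ge\rho_i^{-4}$. We claim that, for $i\equiv a$, each $i$-trace $\Gamma$ contains a phase $R$ such that
\begin{equation}\label{trace}
\sum_{P\in\Gamma}\|f_Q(P)\|^{q_0}\le\avg_{\ell(J)=h_i}\|f_J(R)\|^{q_0}+C_{\gamma_0}(\#\Gamma-1)L^{-4/5},
\end{equation}
where $Q$ is divided into cubes $J$ of side $h_i$.

This is trivial for $i\le0$. Let $i\ge1$, assume the claim for $i-\tau$, and let $R_1,\dots,R_m$ be the phases it provides for the $(i-\tau)$-traces in $\Gamma$. Because $\Xi'$ is $a$-pruned, these traces are also $(i-1)$-traces. Hence $\rho_i^{9/10}\le[R_u-R_v]_Q\le N\rho_i$ for $u\ne v$. Let $I$ and $J$ be subcubes of $Q$ with sides $h_{i-\tau}$ and $h_i$. Since $h_{i-\tau}^d\ge\rho_i^{-1/20}$ and $C_0N\le\rho_i^{1/20}$, (P1) gives
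\[
\rho_i^{4/5}\le[R_u-R_v]_I\le\rho_i^{6/5}\quad\text{and}\quad[R_u-R_v]_J\le\rho_i^{-1}.
\]
By Lemma \ref{level}, $\{R_1,\dots,R_m\}$ is $\gamma_0$-thin on $I$. Apply Lemma \ref{one}(ii) on each $I$, with $R=R_1$ and with $L^{4/5}$ in place of $L$, and average over $I$. This proves \eqref{trace}.

For large $i$, \eqref{trace} yields $2\le\lambda^{q_0}\#\Xi'<1+C_{\gamma_0}NL^{-4/5}\le2$, a contradiction.
\end{proof}

\section{A Carleson-Hunt theorem in superreflexive spaces}\label{sec:main}

From now on $T$ is a Calder\'on-Zygmund operator from $L^2(\mathbb R^n;X)$ to $L^2(\mathbb R^n;Y)$. Its \emph{maximal polynomial modulation} is the sublinear operator
\[
T^*f(x)=\sup_{P\in\mathcal Q}T_\sharp(e(-P)f)(x).
\]
Here is our main result.

\begin{theorem}\label{main}
Let $X$ be superreflexive and let $Y$ be any Banach space. There is a constant $C$, depending only on $X$, $n$, $d$ and $\alpha$, such that
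\[
|\{T^*f>t\}|\le C\,\frac{\|f\|_1}t\log\Big(e+\frac Ht\Big)e^{-t/(CH)}
\]
whenever $t,H>0$, $f\in L^1(\mathbb R^n;X)$ and $\|f\|_\infty\le H$.
\end{theorem}

The proof rests on Theorem \ref{cover} and Lemma \ref{quiet}. The first contains the induction over scales and does not involve $T$. It says that all large local coefficients are accounted for by a family of phases whose total size does not depend on the number of scales.

\begin{theorem}\label{cover}
There is a $\kappa\ge1$ with the following property. Let $f\in L^1(\mathbb R^n;X)$, $\|f\|_\infty\le1$ and $0<\lambda\le1/2$. Then there is a countable family $\mathcal P$ of pairs $(J,R)$, each consisting of a dyadic cube and a phase, such that
\begin{itemize}
\item[{\rm(i)}] $\sum_{(J,R)\in\mathcal P}|J|\le\lambda^{-\kappa}\|f\|_1${\rm;} and
\item[{\rm(ii)}] if $I$ is dyadic and $\|f_I(P)\|>\lambda$, then $I\subset J$ and $[P-R]_I\le\lambda^{-\kappa}$ for some $(J,R)\in\mathcal P$.
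\end{itemize}
\end{theorem}
\begin{proof}
Take $\gamma$ from Proposition \ref{thin}, and then $q$ and $C_\gamma$ from Lemma \ref{one}. Set
\[
\varepsilon=\lambda^q/2,\qquad L=C_\gamma/\varepsilon,\qquad N=\lceil8/\varepsilon\rceil,\qquad\theta=(2^{d+2}C_0N^4)^{-d}.
\]
Say that $P$ is \emph{large on $I$} if $\|f_I(P)\|>\lambda$. By Lemma \ref{one}(i), an $L$-separated set of large phases has at most $N$ elements.

\emph{The construction.} Fix a dyadic cube $Q$. We \emph{visit} certain of its dyadic subcubes $I$, and arrive at each with a finite set $\Xi^-(I)$ that is $L$-separated on $I$. We begin at $Q$, with $\Xi^-(Q)=\emptyset$.

On arrival at $I$, add large phases to $\Xi^-(I)$, one at a time, for as long as the set can be kept $L$-separated on $I$. Call the resulting set $\Xi(I)$. Record the pair $(I,P)$ for each added phase $P$, and let $\nu(I)$ be the number added. If the sum of $\nu$ over all visited cubes containing $I$ exceeds $N$, declare $I$ a \emph{stopping cube of the first kind}. Otherwise there are two cases.

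\emph{Case 1: $\Xi(I)$ is $L$-separated on every child of $I$.} Visit each child $J$, with $\Xi^-(J)=\Xi(I)$.

\emph{Case 2: it is not.} By (P1), some two distinct members of $\Xi(I)$ then satisfy $[P-P']_I\le2^dC_0L\le L/\theta$. Choose an integer $m\ge1$ such that
\[
2^{-m}[P-P']_I\notin\big[(C_0L)^{-1},\,L/\theta\big]\quad\text{for all }P,P'\in\Xi(I).
\]
Each pair rules out at most $1+\log_2(C_0L^2/\theta)$ values of $m$, and $\#\Xi(I)\le N$. So we may take
\[
m\le m^*=N^2\big(1+\log_2(C_0L^2/\theta)\big).
\]
Because of the gap, the relation $2^{-m}[P-P']_I<(C_0L)^{-1}$ is an equivalence relation on $\Xi(I)$, and at least one class is not a singleton. Let $\Xi'$ contain one phase from each class. Divide $I$ into cubes $J$ of side $2^{-m}\ell(I)$ and put $\Xi^-(J)=\Xi'$ for all of them.

Visit those $J$ on which $\Xi'$ is $L$-separated, and declare the others \emph{stopping cubes of the second kind}. By (P3), the latter occupy a proportion at most $C_0N^2\theta^{1/d}\le1/(4N^2)$ of $I$. The dyadic cubes strictly between $I$ and the cubes $J$ are \emph{skipped}. For each skipped cube $I'$, choose a maximal $L$-separated set of large phases on $I'$, and record the corresponding pairs $(I',P)$.

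\emph{The estimates.} Each occurrence of Case 2 discards a phase. So no point lies in more than $N$ cubes at which Case 2 occurs, and the measures of these cubes sum to at most $N|Q|$. It follows that the stopping cubes of the second kind have total measure at most $|Q|/(4N)$, and that the measures of the skipped cubes sum to at most $m^*N|Q|$.

For every cube at which $\Xi^-$ has been defined, let
\[
V(I)=\sum_{P\in\Xi^-(I)}\big(\|f_I(P)\|^q-\varepsilon\big).
\]
At a stopping cube of the second kind, $V\le N$. At a visited cube, Lemma \ref{one}(i) gives
\[
V(I)+\varepsilon\nu(I)\le\sum_{P\in\Xi(I)}\big(\|f_I(P)\|^q-\varepsilon\big)\le1.
\]
If that cube is not a stopping cube, then the middle sum is also at most $\avg_JV(J)$, the mean being over the cubes $J$ into which $I$ was divided. In Case 1 this is Jensen's inequality. In Case 2, equivalent phases satisfy $[P-P']_J\le1/L$ by (P1), so Lemma \ref{one}(ii) applies to each class. Its error, which is $\varepsilon$ for each discarded phase, is canceled by the term $-\varepsilon$ attached to that phase. Thus
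\[
V(I)+\varepsilon\nu(I)\le\avg_JV(J).
\]
Start from $V(Q)=0$, iterate this inequality finitely many times, and use the two upper bounds at the terminal cubes. In the limit,
\[
\varepsilon\sum_{I\text{ visited}}\nu(I)|I|\le|Q|+N\frac{|Q|}{4N}\le2|Q|.
\]
By Chebyshev's inequality, the stopping cubes of the first kind have total measure at most $2|Q|/(\varepsilon N)\le|Q|/4$.

So the stopping cubes fill at most half of $Q$, and the recorded pairs $(J,R)$ satisfy $\sum|J|\le(N+m^*N^2)|Q|$. Every dyadic subcube of $Q$ that is not contained in a stopping cube is either visited or skipped. By maximality it satisfies (ii), with $L$ in place of $\lambda^{-\kappa}$. Now repeat the construction from the beginning in each stopping cube, and continue in this way. Every dyadic subcube of $Q$ is dealt with after finitely many rounds, and the bound for $\sum|J|$ is at most doubled.

Finally, a cube on which some phase is large lies in a maximal dyadic cube $Q$ with $\langle\|f\|\rangle_Q>\lambda$. These maximal cubes have total measure at most $\|f\|_1/\lambda$. Let $\mathcal P$ consist of the pairs recorded in all of them. Since $L$, $N$ and $m^*$ are bounded by fixed powers of $1/\lambda$, the theorem follows.
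\end{proof}

The second ingredient concerns a single phase. Let $\beta$ be a Lipschitz function on $[0,\infty)$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For $k\in\mathbb Z$ let $T_k$ be the operator with kernel
\[
K_k(x,y)=K(x,y)\big(\beta(2^{-k}|x-y|)-\beta(2^{1-k}|x-y|)\big).
\]
Then $K_k(x,\cdot)$ is supported in $B(x,2^k)$, is bounded by $C2^{-kn}$, and satisfies
\begin{equation}\label{holder}
\|K_k(x,y)-K_k(x,y')\|\le C2^{-kn}(2^{-k}|y-y'|)^\alpha\quad\text{for all }y,y'.
\end{equation}
Comparing smooth and sharp truncations gives
\begin{equation}\label{smooth}
\bigg|\,T_\sharp g-\sup_{k_1\le k_2}\Big\|\sum_{k=k_1}^{k_2}T_kg\Big\|\,\bigg|\le CMg.
\end{equation}

For $0<\lambda\le1$, let $m(\lambda)$ be the least integer $m\ge0$ with $2^{-m\alpha}\le\lambda$. We call the pair $(x,k)$ \emph{$\lambda$-quiet for $g$} if at least one of the following holds:
\begin{itemize}
\item[(a)] $Mg(x)\le\lambda$;
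\item[(b)] $\|\langle g\rangle_I\|\le\lambda$ for every dyadic cube $I$ such that $\ell(I)\ge2^{k-m(\lambda)}$ and $3I$ meets $B(x,2^k)$.
\end{itemize}

\begin{lemma}\label{quiet}
Let $g\in L^1(\mathbb R^n;X)$, $\|g\|_\infty\le1$ and $0<\lambda\le1$.
\begin{itemize}
\item[{\rm(i)}] If $(x,k)$ is $\lambda$-quiet for $g$, then $\|T_kg(x)\|\le C\lambda$.
\item[{\rm(ii)}] Given a cube $Q$, let $U(x)$ be the supremum of $\|\sum_{k=k_1}^{k_2}T_kg(x)\|$ over all $k_1\le k_2$ such that $B(x,2^{k_2})\subset Q$ and $(x,k)$ is $\lambda$-quiet for $g$ when $k_1\le k\le k_2$. An empty supremum is zero. Then
\[
\|U\|_s\le Cs\lambda|Q|^{1/s},\qquad2\le s<\infty.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is clear under (a). Under (b), replace $K_k(x,\cdot)$ by one of its values on each dyadic cube of side $2^{k-m(\lambda)}$ that meets $B(x,2^k)$. The resulting sum is at most $C\lambda$ by (b), and the error is at most $C\lambda$ by \eqref{holder}.

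For (ii), note that (a) does not depend on $k$. So $U\le U_a+U_b$, where $U_a$ and $U_b$ are defined using only (a) or only (b). To each we attach a disjoint family $\mathcal W$ of dyadic cubes and an integer $m$.

For $U_a$, take $m=0$ and let $\mathcal W$ consist of the maximal dyadic cubes with $\langle\|g\|\rangle_W>4^n\lambda$. These satisfy $\langle\|g\|\rangle_W\le8^n\lambda$. If $W$ meets $B(x,2^k)$ and $\ell(W)\ge2^k$, then $W\subset B(x,2\ell(W))$, and so $Mg(x)>\lambda$.

For $U_b$, take $m=m(\lambda)$ and let $\mathcal W$ consist of the maximal dyadic cubes that have a child $I$ with $\|\langle g\rangle_I\|>\lambda$. By maximality, $\|\langle g\rangle_W\|\le\lambda$. If $W$ meets $B(x,2^k)$, then so does $3I$, and (b) forces $\ell(I)<2^{k-m}$.

In either case write $g=u+b$, where $u=\langle g\rangle_W$ on each $W\in\mathcal W$ and $u=g$ elsewhere. By the above and Lebesgue's differentiation theorem,
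\[
\|u\|_\infty\le C\lambda,\qquad\int_Wb=0,\qquad\int_W\|b\|\le C\lambda2^{m\alpha}|W|.
\]
Moreover, if $(x,k)$ satisfies the relevant condition, then every $W$ that meets $B(x,2^k)$ has $\ell(W)\le2^{k-m}$, and hence lies in $B(x,2^{k+1})$.

The contribution of $u$ has $L^s$ norm at most $Cs\lambda|Q|^{1/s}$, by \eqref{smooth} and \eqref{CZ} applied to $u\chi_Q$. By \eqref{holder}, the contribution of $b$ is at most a constant times
\[
\Delta(x)=\lambda2^{m\alpha}\sum_{W\subset2Q}\ \sum_{2^k\ge2^m\ell(W)}\big(2^{-k}\ell(W)\big)^\alpha\,\frac{|W|}{2^{kn}}\,\chi_{\{W\subset B(x,2^{k+1})\}}.
\]
This is a Marcinkiewicz integral, and we estimate it by duality as in \cite{FS}. For $h\ge0$,
\[
\int\Delta h\le C\lambda\sum_{W\subset2Q}|W|\inf_WMh\le C\lambda\int_{2Q}Mh\le Cs\lambda|Q|^{1/s}\|h\|_{s'},
\]
since $M$ has norm at most $Cs$ on $L^{s'}$.
\end{proof}

We can now combine the two ingredients.

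\begin{proof}[Proof of Theorem $\ref{main}$]
By homogeneity we may take $H=1$. For $j\ge1$ let $\mathcal P_j$ be the family given by Theorem \ref{cover} for $\lambda=2^{-j}$. Put $m_j=m(2^{-j})$ and $L_j=1+C_02^{(m_j+3)d+\kappa j}$. For $(J,R)\in\mathcal P_j$ write $J^*=2^{m_j+3}J$. Since $m_j\le Cj$, there is a constant $\kappa_1\ge1$ such that
\begin{equation}\label{packing}
\sum_{(J,R)\in\mathcal P_j}|J^*|\le2^{\kappa_1j}\|f\|_1.
\end{equation}
Let $U_{J,R}$ be the function from Lemma \ref{quiet}(ii) for $g=e(-R)f$, $\lambda=2^{1-j}$ and $Q=J^*$. Define
\[
G_j=\sup_{(J,R)\in\mathcal P_j}\big(j2^{-j}\chi_{J^*}+U_{J,R}\big).
\]
We claim that, for each integer $j_0\ge0$,
\begin{equation}\label{pointwise}
T^*f\le C2^{-j_0}+C\sum_{j>j_0}G_j\quad\text{on the set }\{Mf\le2^{-j_0}\}.
\end{equation}

Fix $x$ in this set and a phase $P$, and write $B_k=B(x,2^k)$. Say that $(J,R)\in\mathcal P_j$ \emph{captures} $k$ if $B_k\subset J^*$ and $[P-R]_{B_k}\le L_j$. A pair that captures $k$ also captures every smaller integer. Let $j(k)$ be the least $j>j_0$ for which some pair in $\mathcal P_j$ captures $k$, with $j(k)=\infty$ if there is none. Then $j(k)$ is nondecreasing in $k$. We need the following observation.
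\begin{itemize}
\item[$(*)$] If $j$ is an integer, $j_0<j\le j(k)$ and $[P-P']_{B_k}\le1$, then $(x,k)$ is $2^{1-j}$-quiet for $e(-P')f$.
\end{itemize}
For $j=j_0+1$, condition (a) holds. Otherwise put $i=j-1>j_0$ and suppose that (b) fails. Then $\|f_I(P')\|>2^{-i}$ for some dyadic $I$ such that $\ell(I)\ge2^{k-m_i}$ and $3I$ meets $B_k$. It follows that $B_k\subset2^{m_i+3}I$. Theorem \ref{cover} provides $(J,R)\in\mathcal P_i$ with $I\subset J$ and $[P'-R]_I\le2^{\kappa i}$. Then $B_k\subset J^*$, and (P1) gives $[P-R]_{B_k}\le L_i$. So $j(k)\le i$, a contradiction. This proves $(*)$.

Now fix $k_1\le k_2$ and consider $\sum_{k=k_1}^{k_2}T_k(e(-P)f)(x)$. The terms with $j(k)=\infty$ vanish, by $(*)$ and Lemma \ref{quiet}(i). For finite $j$, the indices with $j(k)=j$ form an interval $Z$ of integers. Suppose it is nonempty. Let $k^*$ be its largest element, and let $(J,R)\in\mathcal P_j$ capture $k^*$. Let $a_j$ be the least integer with $C_0L_j2^{-a_j}\le2^{-j}$, so that $1\le a_j\le Cj$.

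By $(*)$ and Lemma \ref{quiet}(i), the indices $k\in Z$ with $k>k^*-a_j$ contribute at most $Cj2^{-j}$. For the remaining $k\in Z$, (P1) gives
\[
[P-R]_{B_k}\le2^{-j}2^{k-k^*+a_j}\le1.
\]
For every $k$, the size estimate for $K_k$ shows that
\[
\big\|e(P(x))T_k(e(-P)f)(x)-e(R(x))T_k(e(-R)f)(x)\big\|\le C[P-R]_{B_k}.
\]
So in the remaining terms we may replace $P$ by $R$, at a total cost of $C2^{-j}$. By $(*)$ with $P'=R$, all the pairs $(x,k)$ involved are $2^{1-j}$-quiet for $e(-R)f$, and hence the new sum has norm at most $U_{J,R}(x)$. Thus $Z$ contributes at most $CG_j(x)$. Summing in $j$ and using \eqref{smooth} proves \eqref{pointwise}.

Bound the supremum defining $G_j$ by an $\ell^s$ sum. Lemma \ref{quiet}(ii) and \eqref{packing} give
\[
\|G_j\|_s\le C(s+j)\,2^{-j(1-\kappa_1/s)}\|f\|_1^{1/s}.
\]
As in the Christ-Kiselev theorem, a gap between two exponents makes the series converge. For $s\ge2\kappa_1$,
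\[
\Big\|\sum_{j>j_0}G_j\Big\|_s\le C(s+j_0)2^{-j_0}\big(2^{\kappa_1j_0}\|f\|_1\big)^{1/s}.
\]
By \eqref{pointwise} and Chebyshev's inequality, there is a constant $C_2$ such that
\begin{equation}\label{final}
\big|\{T^*f>C_2(s+j_0)2^{-j_0}\}\big|\le|\{Mf>2^{-j_0}\}|+e^{-s}2^{\kappa_1j_0}\|f\|_1.
\end{equation}

If $t\ge2\kappa_1C_2$, take $j_0=0$ and $s=t/C_2$. Since $Mf\le1$ everywhere, $|\{T^*f>t\}|\le e^{-t/C_2}\|f\|_1$, which implies the required bound.

If $t<2\kappa_1C_2$, take $s=2\kappa_1(j_0+1)$, and let $j_0$ be the least nonnegative integer for which $C_2(s+j_0)2^{-j_0}\le t$. Then $2^{j_0}\le Ct^{-1}\log(e+1/t)$. By the weak type $(1,1)$ inequality for $M$, the right side of \eqref{final} is at most $C2^{j_0}\|f\|_1$. This completes the proof.
\end{proof}

\section{In Lebesgue and Lorentz spaces}

Theorem \ref{main} holds for all bounded functions, so it may be applied directly to the pieces of a level set decomposition. Note that $T^*$ is countably subadditive on such decompositions of a locally integrable function, by dominated convergence in each truncated integral.

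For the classical Carleson operator, the weak type bound in the next result is due to Di Plinio and Fragkos \cite{DF}.

\begin{corollary}\label{Lp}
For $1<p<\infty$, $T^*$ is bounded from $L^p(\mathbb R^n;X)$ to $L^p(\mathbb R^n)$. For $1<p\le2$,
\[
\|T^*f\|_{L^{p,\infty}}\le\frac C{p-1}\|f\|_p,
\]
with $C$ independent of $p$.
\end{corollary}
\begin{proof}
If $\|f\|\le\chi_E$, Theorem \ref{main} gives $\|T^*f\|_{L^{p,\infty}}\le C_p|E|^{1/p}$ for all $1<p<\infty$. Since $L^{p,\infty}$ is normable, $T^*$ is bounded from $L^{p,1}(\mathbb R^n;X)$ to $L^{p,\infty}$. Marcinkiewicz interpolation gives the first statement.

For the second, let $H=e^{p'}$. Let $f_0$ be the part of $f$ where $\|f\|\le1$, and for $i\ge1$ let $f_i$ be the part where $H^{i-1}<\|f\|\le H^i$. The $L^2$ bound gives $|\{T^*f_0>1\}|\le C\|f\|_p^p$. Since $H^{p-1}\ge e$, we have $\|f_i\|_1\le e^{1-i}\|f\|_p^p$, and Theorem \ref{main} gives
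\[
|\{T^*f_i>p'i^{-2}\}|\le Ci^3e^{-i}\|f\|_p^p.
\]
Hence $|\{T^*f>3p'\}|\le C\|f\|_p^p$. Apply this to the scalar multiples of $f$.
\end{proof}

\subsection{Application: A Littlewood-Paley function outside the UMD class}
Let $p_t$ be the Poisson kernel on $\mathbb R^n$, let $2\le r<\infty$, and set
\[
g_r(f)(x)=\bigg(\int_0^\infty\|(t\partial_tp_t)*f(x)\|^r\,\frac{dt}t\bigg)^{1/r}.
\]
Mart\'inez, Torrea and Xu \cite{MTX} showed that $g_r$ is bounded from $L^2(\mathbb R^n;X)$ to $L^2$ if and only if $X$ has martingale cotype $r$. Such a space is superreflexive, but it need not be UMD.

\begin{corollary}
If $X$ has martingale cotype $r$, then the operator
\[
f\mapsto\sup_{P\in\mathcal Q}g_r(e(-P)f)
\]
satisfies the estimates of Theorem $\ref{main}$ and Corollary $\ref{Lp}$, with constants that may also depend on $r$.
\end{corollary}
\begin{proof}
Take $Y=L^r((0,\infty),dt/t;X)$ and $K(x,y)v=(t\partial_tp_t(x-y)v)_{t>0}$. Direct integration in $t$ gives the kernel estimates with $\alpha=1$, and \cite{MTX} gives the $L^2$ bound. So a constant multiple $T$ of this operator is a Calder\'on-Zygmund operator. For each fixed $t$ the truncated integrals converge to the full convolution. Fatou's lemma therefore gives $g_r(e(-P)f)\le CT^*f$.
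\end{proof}

\section{In Antonov's class}

The passage from Hunt's inequality to the Orlicz class of $\Phi$ uses doubly exponential levels, as in \cite{An} and \cite{AdR}. We include the short argument.

\begin{theorem}\label{Antonov}
If $f:\mathbb R^n\to X$ is strongly measurable and $\int\Phi(\|f\|)<\infty$, then
\[
|\{T^*f>t\}|\le C\int_{\mathbb R^n}\Phi(\|f\|/t),\qquad t>0.
\]
\end{theorem}
\begin{proof}
Since $\Phi(4u)\le C\Phi(u)$, it suffices to prove that $|\{T^*f>4\}|\le C\int\Phi(\|f\|)$. Let $f_0$ be the part of $f$ where $\|f\|\le e$, and for $i\ge1$ let $f_i$ be the part where $e^{2^{i-1}}<\|f\|\le e^{2^i}$. By Theorem \ref{main}, $|\{T^*f_0>1\}|\le C\|f\|_1$ and
\[
|\{T^*f_i>t\}|\le C2^i\|f_i\|_1/t\quad\text{for }i\ge1,\ t\ge i^{-2}.
\]
Put $v_i=\min\{1,(T^*f_i-i^{-2})_+\}$. Integrating the last estimate over $i^{-2}<t<1+i^{-2}$, we get
\[
\sum_{i\ge1}\int v_i\le C\sum_{i\ge1}2^i\log(1+i^2)\|f_i\|_1\le C\int\Phi(\|f\|).
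\]
At a point where $T^*f_0\le1$ and $\sum v_i<1$, we have $T^*f\le2+\sum i^{-2}<4$. Chebyshev's inequality finishes the proof.
\end{proof}

With $X=Y=\mathbb C$, Theorems \ref{main} and \ref{Antonov} and Corollary \ref{Lp} give the endpoint estimates for the polynomial Carleson operators of \cite{Lie} and \cite{ZK}, in every degree and dimension.

\subsection{Application: Fourier series with values in a UMD space}
We return to the question of Rubio de Francia.

\begin{corollary}\label{Fourier}
Let $X$ be a UMD space and let $f:\mathbb T\to X$ be strongly measurable, with $\int_{\mathbb T}\Phi(\|f\|)<\infty$. Then $S_Nf(x)\to f(x)$ in the norm of $X$ for almost every $x$. In particular, this holds for $f\in L(\log L)^{1+\delta}(\mathbb T;X)$ whenever $\delta>0$.
\end{corollary}
\begin{proof}
Since $X$ is UMD, a constant multiple $T$ of the Hilbert transform is a Calder\'on-Zygmund operator on $L^2(\mathbb R;X)$. Take $n=d=1$ and regard $f$ as a function of period $1$. For $|u|\le1/2$, the Dirichlet kernel differs from $\sin((2N+1)\pi u)/(\pi u)$ by an amount that is bounded uniformly in $N$. Writing the sine in terms of two exponentials, we get
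\begin{equation}\label{Dirichlet}
\sup_N\|S_Nf(x)\|\le CT^*(f\chi_{[-1,2]})(x)+C\|f\|_{L^1(\mathbb T;X)},\qquad0\le x<1.
\end{equation}

Fix $t>0$. By truncating $f$ and taking Fej\'er means, we find $X$-valued trigonometric polynomials $g$ for which $\int_{\mathbb T}\Phi(\|f-g\|/t)$ is arbitrarily small. For any such $g$,
\[
\limsup_{N\to\infty}\|S_Nf-f\|\le\sup_N\|S_N(f-g)\|+\|f-g\|.
\]
Apply \eqref{Dirichlet} and Theorem \ref{Antonov} to $f-g$. They show that the left side is at most $Ct$ outside a set of arbitrarily small measure. Since $t$ was arbitrary, it vanishes almost everywhere.
\end{proof}

Whether $L\log L$ suffices in Corollary \ref{Fourier} or in Theorem \ref{Antonov} is left open.

\end{document}
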